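\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,cite,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\dI}{\,\mathrm{d}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Existence of the Fermi Polaron up to Unitarity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an impurity coupled to an infinite three-dimensional Fermi sea, by an attractive contact interaction with momentum cutoff $\Lambda$, forms a quasi-particle. The ground state is unique, its weight $Z$ is positive, and its effective mass is finite. The coupling need not be small. The result holds for every finite mass ratio $m$ whenever the static phase shift $\delta$ at the Fermi surface is less than $\pi/2$. For $m+1\geq(\Lambda/k_F)^2$ this includes all negative scattering lengths and the unitary point. We also show that $Z$ is of order $m^{-(\delta/\pi)^2}$ for large $m$, and determine how the Fermi edge singularity emerges in this limit.
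\end{abstract}

\section{Introduction}

A single particle immersed in an ideal Fermi gas is one of the basic models of a quasi-particle. With contact forces it is known as the Fermi polaron, and it is realized in strongly polarized atomic gases (see \cite{Schirotzek,Massignan} and references there). For $N$ fermions and an impurity whose mass is $m$ times as large, the Hamiltonian is formally
\begin{equation}\label{ham}
-\frac1m\Delta_{x_0}-\sum_{i=1}^N\Delta_{x_i}-(2\pi)^3g\sum_{i=1}^N\delta(x_0-x_i)
\end{equation}
with $x_i\in\R^3$. The model is studied for the sake of its behavior as $N\to\infty$ at fixed density. The central quantity is the weight $Z$, the squared overlap of the ground state with the non-interacting one. If $Z>0$, the impurity survives as a quasi-particle and produces a sharp line in the spectral function.

There are two ways in which this can fail. For $m=\infty$, infinitely many soft particle-hole pairs are created and $Z=0$ for every $g\neq0$. This is Anderson's orthogonality catastrophe \cite{Anderson,ND}; see \cite{GKM,GKMO} for rigorous results. In one dimension it persists at finite mass \cite{Rosch,Orso}. Secondly, a strong attraction is predicted to turn the ground state into a dressed molecule, again with $Z=0$ \cite{PS,PDZ}. In three dimensions, recoil is expected to remove the first obstruction \cite{RK,Rosch}, and the second is expected to set in only beyond the unitary point, where the scattering length diverges. The evidence at strong coupling comes from experiments, variational states \cite{Chevy,CGL} and numerics. How the polaron turns into Anderson's state as $m\to\infty$ has recently been studied by approximate methods in \cite{PG,Chen}.

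The published mathematical work on \eqref{ham} concerns mainly its definition and its energy. The zero-range model was constructed in \cite{DFT,CDFMT}. Moser and Seiringer proved that it is stable uniformly in $N$ for $m>0.36$ \cite{MS17}, and that the impurity changes the energy of the gas by a bounded amount \cite{MS19}. Griesemer and Linden showed that the variational energies of the physics literature are upper bounds in two dimensions \cite{GL}. These results do not give information on $Z$.

We shall prove that $Z>0$, that the ground state is unique, and that its effective mass is finite, for all $m<\infty$ and all couplings for which the phase shift $\delta$ of a fixed scatterer at the Fermi surface is less than $\pi/2$. This is the point at which the transition to a molecule is expected for heavy impurities \cite{CGL,Chen}. We also prove the law $Z\asymp m^{-(\delta/\pi)^2}$. The proof is not perturbative. It rests on the observation that in three dimensions the fermion determinant along \emph{every} world line of the impurity is positive, precisely up to $\delta=\pi/2$.

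We regularize \eqref{ham} by a cutoff $\Lambda$ on the fermion momenta, as is customary in the physics literature. The cutoff can be arbitrarily large, but at a given negative scattering length our hypothesis then requires $m$ to be large as well. The limit $\Lambda\to\infty$ at fixed mass and scattering length, which corresponds to the model of \cite{MS17}, is not covered here, and neither is the range $\delta\geq\pi/2$.

\section{Model and Main Results}

We choose units in which the Fermi momentum is $1$, and work in the thermodynamic limit, at fixed total momentum $P\in\R^3$.

\subsection{Hamiltonian and Coupling Constant}

Let $\calF$ be the fermionic Fock space over $L^2(\R^3)$. Its vacuum $\Omega$ represents the filled Fermi ball. The operator $c_k^*$ creates a particle if $|k|>1$ and a hole if $|k|<1$, with momentum $k$ and energy $\omega(k)=|k^2-1|$. Let
\[
H_f=\int\omega(k)\,c_k^*c_k\dI k\,,\qquad P_f=\int k\,c_k^*c_k\dI k\,,\qquad
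\psi=\int_{1<|k|<\Lambda}c_k\dI k+\int_{|k|<1}c_k^*\dI k\,.
\]
The operator $\psi$ is bounded. In the frame of the impurity, the Hamiltonian is
\begin{equation}\label{def:H}
H(P)=H_f+\frac1m(P-P_f)^2-g\,\psi^*\psi\,,\qquad g>0\,.
\end{equation}
It is self-adjoint on a domain independent of $P$. It preserves the subspaces $\calF_Q$ on which the number of particles exceeds the number of holes by $Q\in\mathbb Z$. A polaron has $Q=0$, while a molecule on top of the Fermi sea has $Q=1$.

The spectral function of the impurity is the spectral measure $\nu_P$ of $H(P)$ in the state $\Omega$. It is the weak limit of the corresponding measures for the $N+1$ particle system in a periodic box, with the energy of the free Fermi ball subtracted. Indeed, the Dyson series of the Laplace transforms converge uniformly in the volume, and their terms are Riemann sums.

We parametrize the coupling by
\begin{equation}\label{def:kappa}
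\kappa=\frac1g-\mathrm{p.v.}\!\int_{|k|<\Lambda}\frac{\dI k}{k^2-1}=\frac1g-4\pi\left(\Lambda-\artanh\frac1\Lambda\right),\qquad \cot\delta=\frac{\kappa}{2\pi^2}\,.
\end{equation}
Then $\delta\in(0,\pi)$ is the phase shift at the Fermi surface for $m=\infty$. Throughout the paper we assume that
\begin{equation}\label{hyp}
\Lambda\geq\sqrt2\qquad\text{and}\qquad\kappa>0\,,\quad\text{i.e.,}\quad 0<\delta<\pi/2\,.
\end{equation}

The scattering length $a$ of the two-body problem, at finite mass and zero total momentum, is given by $g^{-1}=\frac m{m+1}(4\pi\Lambda-2\pi^2/a)$. Hence
\begin{equation}\label{kappa:a}
\kappa=-\frac{m}{m+1}\,\frac{2\pi^2}{a}+4\pi\left(\artanh\frac1\Lambda-\frac{\Lambda}{m+1}\right).
\end{equation}
If $m+1\geq\Lambda^2$, then $\kappa>0$ for all $a<0$, for $a=\infty$, and for all sufficiently large $a>0$.

\subsection{Ground State and Effective Mass}

Our first main result is the following.

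\begin{theorem}\label{thm1}
Assume \eqref{hyp}, and let $0<m<\infty$.
\begin{itemize}
\item[(a)] The bottom $E$ of the spectrum of $H(P)$ on $\calF_Q$ does not depend on $P$ and $Q$. It is an eigenvalue if and only if $P=0$ and $Q=0$. In this case it is simple, and the normalized ground state $\Psi$ satisfies
\[
Z:=|\langle\Omega|\Psi\rangle|^2>0\,.
\]
\item[(b)] There is an effective mass $m^*$, with $m\leq m^*<\infty$, such that for every $\eta>0$
\begin{equation}\label{peak}
\lim_{P\to0}\ \nu_P\left(\left\{\lambda\,:\,|\lambda-E-P^2/m^*|\leq\eta P^2\right\}\right)=Z\,.
\end{equation}
\end{itemize}
\end{theorem}

The energy $E$ is independent of $P$ and $Q$ because excitations at the Fermi surface carry momentum and charge at no cost. In particular, the ground state is not separated by a gap from the rest of the spectrum. For the same reason the effective mass cannot be read off from $\inf\operatorname{spec}H(P)$. It is defined in \eqref{peak} by the position of a peak of weight $Z$ and width $o(P^2)$, as in Landau's theory. We shall prove Theorem~\ref{thm1} in Section~\ref{sec:thm1}.

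\subsection{Heavy Impurities}

Our second main result describes the crossover to the orthogonality catastrophe.

\begin{theorem}\label{thm2}
Assume \eqref{hyp}, and let $\theta=(\delta/\pi)^2$. There are constants $0<c<C<\infty$ such that, for all $m\geq1$ and $0\leq\eta\leq1$,
\begin{equation}\label{edge}
c\left(\eta+\frac1m\right)^\theta\leq\nu_0\big([E,E+\eta]\big)\leq C\left(\eta+\frac1m\right)^\theta.
\end{equation}
In particular, $c\,m^{-\theta}\leq Z\leq C\,m^{-\theta}$. For given $\Lambda$, the constants can be chosen uniformly for $\kappa$ in compact subsets of $(0,\infty)$.
\end{theorem}

Above the recoil energy $1/m$, the spectral function thus has the edge singularity of Nozi\`eres and De~Dominicis \cite{ND}. The weight that this singularity would put below the recoil energy is, up to a constant, the weight of the quasi-particle. A power law in $m$ has been predicted on physical grounds, see \cite{Rosch,PG,Chen}. By \eqref{kappa:a}, Theorem~\ref{thm2} also applies as $m\to\infty$ at fixed $1/a\leq0$. The exponent then has a limit, which for large $\Lambda$ is close to $(\pi^{-1}\arctan|a|)^2$, and to $1/4$ at unitarity. The proof of Theorem~\ref{thm2} will be given in Section~\ref{sec:thm2}.

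From now on, $c$ and $C$ denote positive constants that depend only on $\Lambda$ and $\kappa$, unless stated otherwise.

\section{Preliminaries}\label{sec:prelim}

In this section we integrate out the fermions along a given world line of the impurity. Such representations are familiar from the physics literature \cite{Rosch,Bour}. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms, and $\jp t=1+|t|$.

The time-ordered propagator of $\psi$ is
\[
G(t,x)=\int_{1<|k|<\Lambda}e^{-t\omega(k)+ik\cdot x}\dI k\quad(t>0)\,,\qquad
G(t,x)=-\int_{|k|<1}e^{t\omega(k)+ik\cdot x}\dI k\quad(t\leq0)\,.
\]
With $\xi=k^2-1$, the angular integration gives, for $t\neq0$,
\begin{equation}\label{Gxi}
G(t,x)=2\pi\sgn(t)\int_{-1}^{\Lambda^2-1}1_{\{t\xi>0\}}\,e^{-t\xi}\,\frac{\sin(\sqrt{1+\xi}\,|x|)}{|x|}\dI\xi\,.
\end{equation}
It follows that, for $j=0,1,2$,
\begin{equation}\label{Gbound}
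|\nabla_x^jG(t,x)|\leq\frac{C}{\jp t(1+|x|)}\,,\qquad|G(t,x)-G(t,0)|\leq\frac{C|x|^2}{\jp t}\,.
\end{equation}
For a continuous path $X:I\to\R^3$ on a compact interval $I$, let $K_X$ be the operator on $L^2(\R)$ with the real kernel $1_I(t)\,G(t-s,X_t-X_s)\,1_I(s)$. The next lemma is the key to our analysis.

\begin{lemma}\label{lem:pos}
For every $I$ and every path $X$, we have $\|K_X\|\leq C$ and
\begin{equation}\label{accr}
g^{-1}-\Re K_X\geq\kappa\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $G$ is even in $x$, the kernel of $\Re K_X$ is obtained by replacing $G$ with $G^{\rm s}(t,x)=\frac12(G(t,x)+G(-t,x))$. We insert $|x|^{-1}\sin(q|x|)=\int_0^q\cos(k|x|)\dI k$ into \eqref{Gxi} and carry out the $\xi$ integration. The result is
\begin{equation}\label{Gs}
G^{\rm s}(t,x)=\pi\int_0^\Lambda\cos(k|x|)\,\frac{e^{-|k^2-1||t|}-e^{-(\Lambda^2-1)|t|}}{|t|}\dI k\,.
\end{equation}
The fraction is non-negative, because $\Lambda^2\geq2$. Hence $|G^{\rm s}(t,x)|\leq G^{\rm s}(t,0)$, and the Schur test gives
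\[
\Re K_X\leq\int_\R G^{\rm s}(t,0)\dI t=2\pi\int_0^\Lambda\ln\frac{\Lambda^2-1}{|k^2-1|}\dI k=4\pi\left(\Lambda-\artanh\frac1\Lambda\right).
\]
This is \eqref{accr}.

The function $k\mapsto|x|^{-1}\sin(k|x|)$ has Lipschitz constant $1$. Therefore \eqref{Gxi} implies
\[
G(t,x)=2\pi\,\frac{\sin|x|}{|x|}\,\frac{1_{\{|t|\geq1\}}}{t}+O(\jp t^{-2})
\]
uniformly in $x$. The remainder is integrable in $t$. Since $|x|^{-1}\sin|x|$ is the average of $e^{in\cdot x}$ over unit vectors $n$, the main term gives an average of truncated Hilbert transforms, conjugated by the unitaries $e^{in\cdot X_t}$. Hence $\|K_X\|\leq C$.
\end{proof}

We call an operator $K$ on $L^2(\R)$ \emph{regular}, with constant $C_0$, if it has a real kernel with $|K(t,s)|\leq C_0\jp{t-s}^{-1}$, $\|K\|\leq C_0$, and $g^{-1}-\Re K\geq\kappa$. In all our applications, $C_0$ depends only on $\Lambda$ and $\kappa$. For regular $K$ we define
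\[
\calT=(g^{-1}-K)^{-1}\,,\qquad\text{so that}\quad\|\calT\|\leq\kappa^{-1}\,.
\]

Let $\Ex$ denote the expectation for the Brownian motion in $\R^3$ with $\Ex\,e^{iP\cdot X_t}=e^{-tP^2/m}$, and let
\[
D_I(X)=e^{4\pi g|I|/3}\det\nolimits_2(1-gK_X)\,,
\]
with $\det_2$ the regularized Fredholm determinant. By a \emph{product vector} we mean a vector $c^*(f_1)\cdots c^*(f_n)\Omega$, where each $f_i$ is bounded, has compact support, and vanishes either inside or outside the Fermi ball. These vectors span a dense subspace of each $\calF_Q$.

\begin{lemma}\label{lem:FK}
We have $D_I(X)>0$ for every path. For product vectors $\Phi,\Phi'\in\calF_Q$,
\begin{equation}\label{FK}
\langle\Phi|e^{-TH(P)}\Phi'\rangle=\Ex\left[e^{iP\cdot X_T}D_{[0,T]}(X)\,M_{\Phi,\Phi'}(X)\right].
\end{equation}
Here $M_{\Omega,\Omega}=1$. In general, $M_{\Phi,\Phi'}$ is, up to a fixed sign, the determinant of a matrix with entries
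\begin{equation}\label{entries}
M^0_{ij}+\langle u_i|\calT v_j\rangle\,.
\end{equation}
Its rows and columns correspond to those factors of $\Phi'$ (placed at time $0$) and of $\Phi$ (placed at time $T$) that lower and raise the charge, respectively. The functions $u_i,v_j$ are bounded by $C\jp{t}^{-1}$ or $C\jp{T-t}^{-1}$, according to the end to which they belong, and depend only on the increment of $X$ between that end and $t$. The number $M^0_{ij}$ vanishes if $i$ and $j$ belong to the same end, and is bounded by $C\jp T^{-1}$ otherwise. The constants may depend on $\Phi$ and $\Phi'$.
\end{lemma}

\begin{proof}
The function $g'\mapsto\det_2(1-g'K_X)$ is real and continuous, and by \eqref{accr} it has no zero in $[0,g]$. This proves positivity.

We expand $e^{-TH(P)}$ in its Dyson series, which converges for all $g$, and use $e^{-t(P-P_f)^2/m}=\Ex\,e^{i(P-P_f)\cdot X_t}$. For a fixed path we apply Wick's theorem, and sort the contractions into closed loops and open chains. For small $g$, the loops sum to
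\[
\exp\Big(\tfrac{4\pi}3gT-\sum\nolimits_{n\geq2}\tfrac{g^n}n\Tr K_X^n\Big)=D_{[0,T]}(X)\,,
\]
and the chains joining two external operators sum to \eqref{entries}. Here $M^0_{ij}$ is their direct contraction, and $u_i,v_j$ are their contractions with the fields at $(t,X_t)$. All of these have the form $\int f(k)e^{-r\omega(k)+ik\cdot x}\dI k=O(\jp r^{-1})$, with $r$ the time difference. The identity extends to the given $g$ by analyticity, since $1-g'K_X$ is invertible for $0\leq g'\leq g$.
\end{proof}

The same proof applies if $P$ is a piecewise constant, possibly complex, function of time. The factor $e^{iP\cdot X_T}$ is then replaced by $\exp(i\int P\cdot\mathrm dX)$.

The next lemma is a Combes--Thomas estimate \cite{CT} on a logarithmic scale.

\begin{lemma}\label{lem:weight}
There is an $\epsilon_0\in(0,1/4)$ such that $\|\rho\calT\rho^{-1}\|\leq2/\kappa$ for all regular $K$ and all positive functions $\rho$ with
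\[
\frac{\rho(t)}{\rho(s)}\leq\max\left\{\frac{\jp t}{\jp s},\frac{\jp s}{\jp t}\right\}^{2\epsilon_0}.
\]
\end{lemma}

\begin{proof}
By truncation we may assume that $\rho$ and $\rho^{-1}$ are bounded. We have $\jp{t-s}\geq|\jp t-\jp s|$, so the kernel of $\rho K\rho^{-1}-K$ is dominated by a homogeneous function of $(\jp t,\jp s)$ of degree $-1$. The Schur test with the function $\jp t^{-1/2}$ gives
\[
\|\rho K\rho^{-1}-K\|\leq2C_0\int_0^\infty\frac{\max\{x,1/x\}^{2\epsilon_0}-1}{|x-1|\sqrt x}\dI x\,.
\]
For small $\epsilon_0$ this is at most $\kappa/2$, and then $\Re\rho(g^{-1}-K)\rho^{-1}\geq\kappa/2$.
\end{proof}

We shall need the interaction between the half-lines $t<0$ and $t>0$. Write $K=K^{\rm d}+K^{\rm o}$, where $K^{\rm o}$ is the part of the kernel with $ts<0$, and assume that $\|K^{\rm o}\|_2<\infty$. For $0\leq\sigma\leq1$, the operator $K^{\rm d}+\sigma K^{\rm o}$ is a convex combination of $K$ and $\sgn(t)K\sgn(t)$, hence regular. Let $\calT_\sigma=(g^{-1}-K^{\rm d}-\sigma K^{\rm o})^{-1}$, and define
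\begin{equation}\label{def:Delta}
\Delta(K)=-\int_0^1\sigma\Tr\left[\calT_\sigma K^{\rm o}\calT_0K^{\rm o}\right]\dI\sigma\,.
\end{equation}
We differentiate the relevant determinants with respect to $\sigma$, using $\calT_\sigma-\calT_0=\sigma\calT_\sigma K^{\rm o}\calT_0$ and the fact that $\calT_0$ is block diagonal. This shows that
\begin{equation}\label{factor}
e^{\Delta(K)}=\det\nolimits_2(1-\calT_0K^{\rm o})\,,\qquad
D_{[-S,T]}(X)=D_{[-S,0]}(X)\,D_{[0,T]}(X)\,e^{\Delta(K_X)}\,.
\end{equation}

For $L\in\{1,2,4,\dots\}$ and $0<\epsilon\leq\epsilon_0$, let $\chi_L$ be the indicator function of $\{L\leq\jp t<2L\}$, and let $\rho_L(t)=\min\{\jp t/L,L/\jp t\}^\epsilon$. All sums over $L$ below run over these dyadic values. The value of $\epsilon$ will be fixed in Section~\ref{sec:deloc}.

\begin{lemma}\label{lem:loc}
Let $K$ and $K'$ be regular, with $K^{\rm o}$ and $K'^{\rm o}$ Hilbert--Schmidt. Then
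\begin{equation}\label{loc}
|\Delta(K)-\Delta(K')|\leq C\sum_Lb(L)\,n(L)\,,
\end{equation}
where $b(L)=\min\{1,\|\chi_L(K-K')\|_2\}$ and $n(L)=\|K^{\rm o}\rho_L\|_2+\|K'^{\rm o}\rho_L\|_2$. Moreover, $n(L)\leq C$.
\end{lemma}

\begin{proof}
The bound $|K^{\rm o}(t,s)|\leq C_0(1+|t|+|s|)^{-1}$ implies that $\|K^{\rm o}\chi_L\|_2$, $\|\chi_LK^{\rm o}\|_2$, $\|K^{\rm o}\rho_L\|_2$ and $\|\rho_L^{-1}K^{\rm o}\rho_L^2\|_2$ are bounded uniformly in $L$. The same holds for $K'$. With $B=K-K'$ and $B_\sigma=B^{\rm d}+\sigma B^{\rm o}$, we conclude that
\[
\|\chi_LB^{\rm o}\|_2\leq Cb(L)\,,\qquad\|\chi_LB_\sigma\|\leq Cb(L)\,.
\]
In \eqref{def:Delta} we replace the four factors by their primed versions one at a time. We use $\calT_\sigma-\calT'_\sigma=\calT_\sigma B_\sigma\calT_\sigma'$, and insert $1=\sum_L\chi_L$ to the left of $B$. By cyclicity, each resulting trace is bounded by $C$ times an expression of one of the two forms
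\[
\|\chi_LB^{\rm o}\|_2\,\|K^{\rm o}\calT\chi_L\|_2\,,\qquad\|\chi_LB_\sigma\|\,\|K^{\rm o}\calT K^{\rm o}\calT\chi_L\|_1\,,
\]
where each $K^{\rm o}$ and $\calT$ may be primed, and $\calT$ may carry an index. By Lemma~\ref{lem:weight}, $\|K^{\rm o}\calT\chi_L\|_2\leq Cn(L)$ and
\[
\|K^{\rm o}\calT K^{\rm o}\calT\chi_L\|_1\leq\|K^{\rm o}\rho_L\|_2\,\|\rho_L^{-1}\calT\rho_L\|\,\|\rho_L^{-1}K^{\rm o}\rho_L^2\|_2\,\|\rho_L^{-2}\calT\chi_L\|\leq Cn(L)\,.\qedhere
\]
\end{proof}

\section{Delocalization and Mixing}\label{sec:deloc}

A \emph{past} is a continuous path $p:[-S,0]\to\R^3$ with $p_0=0$ and $S\geq0$. We write $p\circ X$ for its concatenation with a path $X$ on $[0,T]$. Let $\mu_{T,p}$ be the probability measure whose density with respect to Brownian motion on $[0,T]$ is proportional to $D_{[-S,T]}(p\circ X)$. For $S=0$ we write $\mu_T$. If we condition $\mu_{T,p}$ on the path up to some time, the subsequent increments are again distributed according to a measure of this form.

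The spreading of the paths is measured by
\[
W(\tau)=\sup\ \Ex_{\mu_{T,p}}\frac1{1+|X_t-X_s-y|^2}\,,
\]
where the supremum is over all $T$, $p$, $y\in\R^3$, and $s,t\in[0,T]$ with $|t-s|\geq\tau$. The function $W$ is non-increasing and bounded by $1$.

\begin{prop}\label{prop:deloc}
There is a $\beta\in(0,1/2]$, independent of $m$, such that $W(\tau)\leq C(m/\tau)^\beta$ for all $\tau>0$.
\end{prop}

\begin{proof}
We use a continuous deformation of the paths, in the spirit of Mermin and Wagner \cite{MW}, to derive a closed inequality for $W$.

Let $h$ be a Lipschitz function that vanishes for $t\leq0$, and let $e$ be a unit vector. We denote by $\partial$ the derivative of a functional of $X$ in the direction $he$. Let $A=-\ln D_{[-S,T]}(p\circ X)$, and let $K_j$ be defined like $K_{p\circ X}$, with $(e\cdot\nabla_x)^jG$ in place of $G$. Then $\partial K_j=[h,K_{j+1}]$ and $\partial A=\Tr[(\calT-g)\partial K_0]$. Since $[h,\calT]=\calT[h,K_0]\calT$, we find
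\[
\partial^2A=\Tr\left[\calT[h,K_1]\calT[h,K_1]\right]-\Tr\left[\calT[h,K_0]\calT[h,K_2]\right].
\]
From \eqref{Gbound} and $\|\calT\|\leq\kappa^{-1}$ we obtain, with $X$ standing for the concatenated path,
\begin{equation}\label{hess}
|\partial^2A|\leq C\iint_{[-S,T]^2}\frac{(h(u)-h(v))^2}{\jp{u-v}^2\,(1+|X_u-X_v|^2)}\dI u\dI v\,.
\end{equation}
Gaussian integration by parts gives, for $\mu=\mu_{T,p}$ and bounded functionals $f$ with bounded derivative,
\begin{equation}\label{ibp}
\Ex_\mu\partial f=\Ex_\mu[fN_e]\,,\qquad N_e=\frac m2\int_0^Th'\,e\cdot\mathrm dX+\partial A\,,\qquad
\Ex_\mu N_e^2=\frac m2\int_0^Th'^2+\Ex_\mu\partial^2A\,.
\end{equation}

Fix $0\leq s<t\leq T$, and let $Y=X_t-X_s-y$ and $w=\Ex_\mu(1+Y^2)^{-1}$. The vector field $Y/(1+Y^2)$ has divergence at least $(1+Y^2)^{-1}$, and length at most $(1+Y^2)^{-1/2}$. We apply \eqref{ibp} to its three components and use the Cauchy--Schwarz inequality, as in the proof of Hardy's inequality. This yields
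\begin{equation}\label{hardy}
(h(t)-h(s))^2\,w\leq\sum_{i=1}^3\Ex_\mu N_{e_i}^2\,.
\end{equation}

To choose $h$, we introduce
\[
U(x)=m+\int_0^xW(u)\dI u\,,\qquad V(x)=\int_0^x\frac{\dI u}{U(u)}\,.
\]
Both functions are increasing and concave. In particular, $x/U(x)$ is increasing, $W(x)\leq U(x)/x$, and $x/U(x)\leq V(x)$. With $r=t-s$, we take
\[
h(u)=\left[V(r/2)-V(|u-t|)\right]_+\,.
\]
Then $h(t)-h(s)=V(r/2)\geq V(r)/2$, and $h$ is supported in $[r/2,\infty)$.

In the expectation of \eqref{hess}, the factor $(1+|X_u-X_v|^2)^{-1}$ can be replaced by $W(|u-v|)$ if $u,v\geq0$, and by $W(r/2)$ if one of the two variables is negative. For the resulting quadratic form we use Plancherel's theorem and
\[
\int_0^\infty\frac{1-\cos\zeta u}{u^2}\,W(u)\dI u\leq\frac{\zeta^2}2\int_0^{1/|\zeta|}W(u)\dI u+2|\zeta|\,W(1/|\zeta|)\,.
\]
With $x_\zeta=\min\{r,1/|\zeta|\}$, we conclude that
\[
\Ex_\mu N_e^2\leq C\int_\R|\hat h(\zeta)|^2\left(\zeta^2U(1/|\zeta|)+\frac{U(r)}{r^2}\right)\dI\zeta\leq C\int_\R|\hat h(\zeta)|^2\,\frac{U(x_\zeta)}{x_\zeta^2}\dI\zeta\,.
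\]
Since $1/U$ is decreasing, the integral in the following formula is non-negative and bounded by the contribution of the first half-period. Hence, for $\zeta>0$,
\[
|\hat h(\zeta)|=\frac2\zeta\int_0^{r/2}\frac{\sin\zeta v}{U(v)}\dI v\leq2\int_0^{\pi x_\zeta}\frac{v}{U(v)}\dI v\leq C\frac{x_\zeta^2}{U(x_\zeta)}\,.
\]
Therefore $\Ex_\mu N_e^2\leq C\int_\R x_\zeta^2\,U(x_\zeta)^{-1}\dI\zeta=2C\,(r/U(r)+V(r))\leq4CV(r)$. Inserting this into \eqref{hardy} gives $w\leq C_1/V(r)$, for some $C_1\geq1$ independent of $m$. Taking the supremum, we arrive at
\begin{equation}\label{closed}
W(\tau)\,V(\tau)\leq C_1\qquad\text{for all }\tau>0\,.
\end{equation}

This inequality forces a power law, no matter how large $C_1$ is. Indeed, $(UV)'=WV+1\leq C_1+1$, and hence $U(\tau)V(\tau)\leq\tau/\beta$ with $\beta=(C_1+1)^{-1}$. It follows that $(\ln V)'=1/(UV)\geq\beta/\tau$. Since $U\leq2m$ on $[0,m]$, we have $V(m)\geq1/2$, and thus $V(\tau)\geq\frac12(\tau/m)^\beta$ for $\tau\geq m$. Together with \eqref{closed} and $W\leq1$, this proves the claim.
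\end{proof}

We now fix $\epsilon=\min\{\epsilon_0,\beta/4\}$. Let $p$ and $q$ be any two pasts, let $X$ be distributed according to $\mu_{T,q}$, and let $K=K_{p\circ X}$. For $v<0<u$, the expectation of $|K(u,v)|^2+|K(v,u)|^2$ is at most $CW(u)\jp{u-v}^{-2}$. Proposition~\ref{prop:deloc} thus gives $\Ex_{\mu_{T,q}}\|K^{\rm o}\chi_L\|_2^2\leq C\min\{1,(m+1)/L\}^\beta$. We decompose $\rho_L$ dyadically and use $2\epsilon<\beta$ to obtain
\begin{equation}\label{nL}
\Ex_{\mu_{T,q}}\|K_{p\circ X}^{\rm o}\,\rho_L\|_2\leq C\min\left\{1,\frac{m+1}L\right\}^\epsilon.
\end{equation}
Lemma~\ref{lem:loc}, with $K'=0$, then shows that $\Delta_p(X):=\Delta(K_{p\circ X})$ satisfies
\begin{equation}\label{EDelta}
\Ex_{\mu_{T,q}}|\Delta_p|\leq C\ln(m+2)
\end{equation}
uniformly in $T$, $p$ and $q$.

\begin{prop}\label{prop:mix}
There are constants $c,C>0$, depending also on $m$, such that
\[
|\mu_{T,p}(B)-\mu_{T,p'}(B)|\leq Cr^{-c}
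\]
for all pasts $p,p'$, all $1\leq r\leq T$, and all events $B$ that depend only on the increments of $X$ in $[r,T]$.
\end{prop}

\begin{proof}
The argument is of the type used for chains with long memory, cf.\ \cite{BFG}. By \eqref{factor}, the density of $\mu_{T,p}$ with respect to $\mu_{T,p'}$ is proportional to $e^{\Delta_p-\Delta_{p'}}$. The sum of the two relative entropies of these measures therefore equals
\[
J=\Ex_{\mu_{T,p}}[\Delta_p-\Delta_{p'}]-\Ex_{\mu_{T,p'}}[\Delta_p-\Delta_{p'}]\,.
\]
Their total variation distance is at most $\min\{\sqrt{J/2},\,1-\frac12e^{-J}\}$, by the inequalities of Pinsker and of Bretagnolle and Huber \cite[Sect.~2.4]{Tsy}. By \eqref{EDelta}, this distance is always bounded by some $\gamma<1$.

Suppose that $p$ and $p'$ coincide on $[-r,0]$. Then the kernel of $K_{p\circ X}-K_{p'\circ X}$ vanishes on $[-r,\infty)^2$, and $b(L)\leq C(L/r)^{1/2}$ in Lemma~\ref{lem:loc}. With \eqref{nL} this gives $J\leq Cr^{-\epsilon}$, so that the distance is at most $Cr^{-\epsilon/2}$.

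Let $d(r)$ be the supremum of the quantity to be estimated. For an event $B$ that depends on the increments in $[2r,T]$, we condition on the path $y$ on $[0,r]$. Writing $\mu_{p\circ y}$ for the conditional measure, we have
\[
\mu_{T,p}(B)-\mu_{T,p'}(B)=\int\mu_{p\circ y}(B)\,(\mu_{T,p}-\mu_{T,p'})(\mathrm dy)+\int\left(\mu_{p\circ y}(B)-\mu_{p'\circ y}(B)\right)\mu_{T,p'}(\mathrm dy)\,.
\]
The integrand of the first term has oscillation at most $d(r)$. Hence $d(2r)\leq\gamma\,d(r)+Cr^{-\epsilon/2}$. As $d$ is non-increasing, the claim follows by iteration.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec:thm1}

In this section, constants may depend on $m$. We first define $E$ as the bottom of the support of $\nu_0$, and $Z$ as $\nu_0(\{E\})$. Let
\[
F(T)=\langle\Omega|e^{-T(H(0)-E)}\Omega\rangle\,,\qquad R(T)=\frac{F(T)^2}{F(2T)}\leq1\,.
\]
The function $F$ decreases from $1$ to $Z$.

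\subsection{Positivity of the Weight}

We use the criterion for the existence of a ground state that is familiar from Nelson's model \cite{LMS}. Shift time so that $\mu_{2T}$ lives on $[-T,T]$. The Brownian increments on the two halves of this interval are independent. Hence \eqref{FK} and \eqref{factor} give
\[
R(T)=\Ex_{\mu_{2T}}e^{-\Delta(K_X)}\,,\qquad R(T)^{-1}=\Ex_{\mu_T\otimes\mu_T}e^{\Delta(K_X)}\,.
\]
By Jensen's inequality,
\begin{equation}\label{jensen}
-\Ex_{\mu_{2T}}\Delta(K_X)\leq\ln R(T)\leq-\Ex_{\mu_T\otimes\mu_T}\Delta(K_X)\,.
\end{equation}
We condition on the first half of the path and apply \eqref{EDelta}. This shows that $\inf_TR(T)>0$.

On the other hand, for any $\eta>0$,
\[
F(T)\leq\nu_0([E,E+\eta])^{1/2}F(2T)^{1/2}+e^{-\eta T}\,,\qquad F(2T)\geq e^{-\eta T}\nu_0([E,E+\eta/2])\,.
\]
Thus $\limsup_{T\to\infty}R(T)\leq\nu_0([E,E+\eta])$. Letting $\eta\to0$, we conclude that $Z>0$.

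\subsection{Ground States}

The entries \eqref{entries} are bounded uniformly in $T$ and $X$. Hence
\begin{equation}\label{FK2}
\langle\Phi|e^{-T(H(P)-E)}\Phi'\rangle=F(T)\,\Ex_{\mu_T}\left[e^{iP\cdot X_T}M_{\Phi,\Phi'}\right]
\end{equation}
is bounded as $T\to\infty$ for all product vectors. It follows that $H(P)\geq E$ on $\calF$ for every $P$. The limit of \eqref{FK2} is $\langle\Phi|\Pi_P\Phi'\rangle$, where $\Pi_P$ projects onto the kernel of $H(P)-E$.

We apply Lemma~\ref{lem:weight} with $\rho=\jp t^{\pm\epsilon}$. It shows that an entry \eqref{entries} joining opposite ends is $O(T^{-\epsilon})$, uniformly in $X$. If $Q\neq0$, the numbers of rows and columns belonging to time $0$ differ, so every term of the determinant contains such an entry. Hence $\Pi_P=0$ on $\calF_Q$.

Let $Q=0$. Up to $O(T^{-\epsilon})$, only contractions within the same end contribute, and $M_{\Phi,\Phi'}$ factorizes into $M_{\Phi,\Omega}M_{\Omega,\Phi'}$. Consider an entry $\langle u|\calT v\rangle$ belonging to time $0$. Let $K'$ and $\calT'$ be the operators for the path restricted to $[0,r]$. We have $\calT-\calT'=\calT(K-K')\calT'$, and the kernel of $K-K'$ vanishes on $(-\infty,r]^2$. By Lemma~\ref{lem:weight}, the functions $\calT'v$ and $\calT^*u$ have norm $O(r^{-\epsilon})$ on $(r,\infty)$. Replacing $\calT$ by $\calT'$, and truncating $u$ and $v$ to $[0,r]$, therefore changes the entry by $O(r^{-\epsilon})$. The same reasoning applies at time $T$. For $T>2r$ we thus have, uniformly in $X$,
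\[
M_{\Phi,\Omega}=A_r+O(r^{-\epsilon})\,,\qquad M_{\Omega,\Phi'}=B_r+O(r^{-\epsilon})\,,\qquad M_{\Phi,\Phi'}=A_rB_r+O(r^{-\epsilon})\,,
\]
where $A_r$ and $B_r$ are uniformly bounded functions of the increments in $[T-r,T]$ and $[0,r]$, respectively.

For $P=0$, Proposition~\ref{prop:mix} shows that the covariance of $A_r$ and $B_r$ tends to zero as $T\to\infty$. Letting $r\to\infty$ afterwards, we obtain
\[
\langle\Phi|\Pi_0\Phi'\rangle=Z^{-1}\langle\Phi|\Pi_0\Omega\rangle\langle\Omega|\Pi_0\Phi'\rangle\,.
\]
Hence $\Pi_0$ has rank one, and its range is spanned by the unit vector $\Psi=Z^{-1/2}\Pi_0\Omega$.

For $P\neq0$ we use \eqref{ibp} with $e=P/|P|$. We let $h$ equal $0$ on $[0,r]$ and $1$ on $[T-r,T]$, and be linear in between. Then $\partial A_r=\partial B_r=0$, and \eqref{hess} gives, for $T\geq4r$,
\[
P^2\left|\Ex_{\mu_T}\left[e^{iP\cdot X_T}A_rB_r\right]\right|^2\leq C\,\Ex_{\mu_T}N_e^2\leq C\,\frac{U(T)}T\,.
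\]
This tends to zero as $T\to\infty$, by Proposition~\ref{prop:deloc}. Hence $\Pi_P=0$.

It remains to show that $E$ is in the spectrum for all $P$ and $Q$. Let $|k_0|=1$, and let $f_j$ be the normalized indicator function of the part of $\{|k-k_0|<1/j\}$ that lies outside (or inside) the Fermi ball. Then $\|[\psi^*\psi,c^*(f_j)]\|\leq C\|f_j\|_{L^1}\to0$. For $\Phi$ in the core of vectors with finitely many excitations and bounded momenta, it follows that
\[
H(P+k_0)c^*(f_j)\Phi-c^*(f_j)H(P)\Phi\to0\,,\qquad\|c^*(f_j)\Phi\|\to\|\Phi\|\,.
\]
By Weyl's criterion, the spectrum in the sector $(P,Q)$ is contained in the spectrum in each of the sectors $(P+k_0,Q\pm1)$. Every sector is reached from $(0,0)$ in finitely many such steps. This proves part (a).

\subsection{Effective Mass}

As in \cite{Spohn,BS}, we obtain the effective mass from a central limit theorem for the path. For $\lambda\in\R^3$, the real part of $H(-i\lambda)$ is $H(0)-\lambda^2/m\geq E-\lambda^2/m$. The remark after Lemma~\ref{lem:FK} thus gives, for $0\leq s\leq t\leq T$,
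\begin{align}\nonumber
\Ex_{\mu_T}e^{\lambda\cdot(X_t-X_s)}&=F(T)^{-1}\left\langle\Omega\left|e^{-(T-t)(H(0)-E)}e^{-(t-s)(H(-i\lambda)-E)}e^{-s(H(0)-E)}\right.\Omega\right\rangle\\
&\leq\frac{\sqrt{F(2s)F(2T-2t)}}{F(T)}\,e^{\lambda^2(t-s)/m}\,.\label{gauss}
\end{align}

Consider the increments $X_{s+j}-X_{s+j-1}$, $j\geq1$, under $\mu_T$. As $s$ and $T-s$ tend to infinity, their joint characteristic functions converge to
\[
\langle\Psi|e^{-(H(P_n)-E)}\cdots e^{-(H(P_1)-E)}\Psi\rangle\,.
\]
The limit is a stationary sequence, whose law is invariant under rotations and reflections. Let $S_n$ be the first coordinate of its partial sums. By \eqref{gauss}, all moments are finite and $\operatorname{Var}S_n\leq2n/m$. By Proposition~\ref{prop:deloc}, $\operatorname{Var}S_n\to\infty$. The bound of Proposition~\ref{prop:mix} passes to the limit. It says that the sequence is $\varphi$-mixing, with $\varphi(r)\leq Cr^{-c}$.

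We use three classical facts about centered stationary sequences.
\begin{itemize}
\item The maximal correlation at distance $r$ is at most $2\varphi(r)^{1/2}$ \cite[Thm.~17.2.3]{IL}.
\item If the maximal correlations at the distances $2^j$ are summable and $\operatorname{Var}S_n\to\infty$, then $n^{-1}\operatorname{Var}S_n$ has a finite positive limit \cite{Bradley}.
\item If the sequence is $\varphi$-mixing, has a finite moment of some order greater than $2$, and $\operatorname{Var}S_n\to\infty$, then $S_n/\sqrt{\operatorname{Var}S_n}$ converges in law to a standard Gaussian \cite[Thm.~18.5.1]{IL}.
\end{itemize}
We denote the limit of $n^{-1}\operatorname{Var}S_n$ by $2/m^*$, so that $m\leq m^*<\infty$. The characteristic function of $S_n$ at $|P|$ is $\langle\Psi|e^{-n(H(P)-E)}\Psi\rangle$, which is monotone in $n$. Hence
\[
\lim_{P\to0}\langle\Psi|e^{-t(H(P)-E)/P^2}\Psi\rangle=e^{-t/m^*}\qquad\text{for all }t>0\,.
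\]
In other words, the spectral measure of $(H(P)-E)/P^2$ in the state $\Psi$ converges weakly to the point mass at $1/m^*$.

Finally, $\Omega=\sqrt Z\,\Psi+\Phi$ with $\Pi_0\Phi=0$. Since $H(P)\to H(0)$ in the strong resolvent sense, the spectral weight of $\Phi$ in any interval $[E,E+CP^2]$ tends to zero as $P\to0$. This yields \eqref{peak}, and completes the proof of Theorem~\ref{thm1}.\hfill\qed

\begin{remark}
The dimension enters the proof in two ways. The identity \eqref{Gs}, which gives the sharp condition $\delta<\pi/2$ for \eqref{accr}, is special to three dimensions. In addition, the decay of $G$ in $x$ turns the spreading of the paths into a weaker interaction, and this closes the inequality \eqref{closed}. There is no such decay in one dimension. The finiteness of $m$ is needed only to start the argument, through the bound $V(m)\geq1/2$.
\end{remark}

\section{Proof of Theorem~\ref{thm2}}\label{sec:thm2}

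Let $m\geq1$. From here on, constants are again independent of $m$, and all estimates are locally uniform in $\kappa$. With $\ell(T)=\max\{1,\min\{T,m\}\}$, we define
\[
\Theta=1+\sup_{T>0}\left|\ln R(T)+\theta\ln\ell(T)\right|.
\]
For each $m$ this is finite, since $\inf R>0$. We shall show that $\Theta\leq C$.

Iterating $\ln F(T)=\frac12\ln R(T)+\frac12\ln F(2T)$ and using $F\geq Z>0$, we find that $\ln F(T)=\sum_{j\geq0}2^{-j-1}\ln R(2^jT)$. Since $\ell(T)\leq\ell(2^jT)\leq2^j\ell(T)$, this implies
\begin{equation}\label{FTheta}
\left|\ln F(T)+\theta\ln\ell(T)\right|\leq C\Theta\,.
\end{equation}

For $T\leq1$ we have $|\ln R(T)|\leq C$, by \eqref{def:Delta} and \eqref{jensen}. Let $T\geq1$ and $\tau=\min\{T,m\}$. We shall compare $K_X$ with the operator $K^\infty$ of a fixed scatterer, which has the kernel $G(t-s,0)$ on $\R^2$, after smoothing its symbol on the scale $1/\tau$.

\subsection{The Fixed Scatterer}

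\begin{lemma}\label{lem:static}
For $\tau\geq1$ there is a regular convolution operator $K'$, with kernel $G'(t-s)$, such that
\begin{equation}\label{Gprime}
\int_\R|G'(t)-G(t,0)|^2\dI t\leq\frac C\tau\,,\qquad\int_\R t^2|G'(t)|^2\dI t\leq C\tau\,,\qquad|\Delta(K')-\theta\ln\tau|\leq C\,.
\end{equation}
\end{lemma}

\begin{proof}
The symbol of $1-gK^\infty$ is
\[
\alpha(\zeta)=1-g\int_\R G(t,0)e^{i\zeta t}\dI t=1-2\pi g\int_{-1}^{\Lambda^2-1}\frac{\sqrt{1+\xi}}{\xi-i\zeta}\dI\xi\,.
\]
It satisfies $\Re\alpha\geq g\kappa$, by the proof of Lemma~\ref{lem:pos}. It is smooth up to $\zeta=0$ from either side, with $\alpha(0\pm)=g(\kappa\mp2\pi^2i)$. Hence $\phi=\ln\alpha$ has a jump of size $-2i\delta$ at the origin. At infinity, $\phi^{(j)}=O(|\zeta|^{-1-j})$. We write $\phi(\zeta)=\int f(t)e^{i\zeta t}\dI t$. The function $f$ is real. It is bounded, because $G(\,\cdot\,,0)$ is bounded and $\phi-(\alpha-1)$ is integrable. Two integrations by parts give
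\begin{equation}\label{fasym}
f(t)=-\frac{\delta}{\pi t}+O(t^{-2})\qquad\text{for }|t|\geq1\,.
\end{equation}

Let $f_\tau(t)=f(t)e^{-|t|/\tau}$, let $\phi_\tau$ be its Fourier transform, and let $\alpha_\tau=e^{\phi_\tau}$. We define $K'$ by requiring that $1-gK'$ have the symbol $\alpha_\tau$. The function $\phi_\tau$ is a Poisson average of $\phi$, and the set
\[
\{z\,:\,|\Im z|<\pi/2\,,\ \Re e^z\geq g\kappa\}
\]
is convex. Therefore $\Re\alpha_\tau\geq g\kappa$, and $\alpha_\tau$ is uniformly bounded. Moreover, $|tG'(t)|\leq C\|\phi_\tau'\|_{L^1}\leq C$, since $\phi$ has bounded variation. Also $|G'(t)|\leq C$, since $f_\tau$ is bounded and $|\alpha_\tau-1-\phi_\tau|\leq C|\phi_\tau|^2$ is integrable. Thus $K'$ is regular. The first two bounds in \eqref{Gprime} follow from Plancherel's theorem and $|f(t)|\leq C\jp t^{-1}$.

Let $\calW(\alpha)$ be the compression to $L^2(\R_+)$ of the convolution operator with symbol $\alpha$. The first identity in \eqref{factor} and the Schur complement formula give
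\[
e^{-\Delta(K')}=\det\left[\calW(\alpha_\tau)\calW(\alpha_\tau^{-1})\right]=\exp\int_0^\infty t\,f_\tau(t)f_\tau(-t)\dI t\,.
\]
The second equality is the formula for the constant in the strong Szeg\H o theorem, cf.\ \cite{Widom}. To see it, let $\phi_\pm$ be the transforms of $f_\tau1_{\{\pm t>0\}}$, and let $A=\calW(\phi_-)$ and $B=\calW(\phi_+)$. The operator in brackets equals $e^Ae^Be^{-A}e^{-B}$. The commutator $[A,B]$ is a product of two Hilbert--Schmidt Hankel operators, and its trace is the integral above. The Helton--Howe--Pincus formula $\det e^Ae^Be^{-A}e^{-B}=e^{\Tr[A,B]}$, valid for bounded operators with trace class commutator \cite{HH}, gives the claim. By \eqref{fasym}, the integral equals $-\theta\ln\tau+O(1)$.
\end{proof}

\subsection{Comparison with the Moving Impurity}

Let $\mu$ be either of the two measures on paths on $[-T,T]$ that appear in \eqref{jensen}. We claim that
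\begin{equation}\label{fourth}
\left(\Ex_\mu|X_t-X_s|^4\right)^{1/4}\leq C\,\Theta^{1/2}\left(\frac{|t-s|}\tau\right)^{1/3}\qquad\text{for }|t-s|\leq\tau\,.
\end{equation}
It suffices to prove this for the measures $\mu_T$ and $\mu_{2T}$ on their own intervals. Suppose first that $[s,t]$ has length $d\leq\tau$, and distance at least $d$ from both ends. By \eqref{FTheta}, the logarithm of the prefactor in \eqref{gauss} is at most $C(\Theta+\ln(\tau/d))$. The resulting Gaussian tail estimate bounds the left side of \eqref{fourth} by
\[
C\,(d/m)^{1/2}\left(\Theta+\ln(\tau/d)\right)^{1/2}.
\]
Since $m\geq\tau$, this implies \eqref{fourth} for such intervals. A general interval is a union of such intervals, whose lengths decrease geometrically towards its two end points. The triangle inequality completes the proof of \eqref{fourth}.

We now apply Lemma~\ref{lem:loc} to $K=K_X$ and the operator $K'$ of Lemma~\ref{lem:static}.

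For $L>\tau/8$ we use $b(L)\leq1$, together with $\Ex_\mu n(L)\leq C(\tau/L)^\epsilon$. For $K_X$, the latter bound is \eqref{nL} if $\tau=m$, and follows from the support of the kernel if $\tau=T$. For $K'$ it follows from $\|K'^{\rm o}\chi_L\|_2^2\leq C\min\{1,\tau/L\}$, which is a consequence of the second bound in \eqref{Gprime}. These scales therefore contribute $O(1)$.

For $L\leq\tau/8$ we use $n(L)\leq C$. The first bound in \eqref{Gprime} gives $\|\chi_L(K^\infty-K')\|_2^2\leq CL/\tau$. In $\|\chi_L(K_X-K^\infty)\|_2^2$, the region $|s|>\tau/2$ also contributes at most $CL/\tau$. In the region $|s|\leq\tau/2$ we apply the second bound in \eqref{Gbound} and \eqref{fourth}. The expectation of its contribution is at most
\[
C\,\Theta^2L\int_0^\tau\frac{(u/\tau)^{4/3}}{\jp u^2}\dI u\leq C\,\Theta^2\frac L\tau\,.
\]
Since $\min\{1,x\}\leq x^{1/2}$, we obtain $\Ex_\mu b(L)\leq C\Theta^{1/2}(L/\tau)^{1/4}$.

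Summing over $L$, we conclude that
\[
\Ex_\mu\left|\Delta(K_X)-\theta\ln\tau\right|\leq C\,\Theta^{1/2}\,.
\]
By \eqref{jensen}, this means that $\Theta\leq C\Theta^{1/2}$, and hence $\Theta\leq C$. The bound \eqref{FTheta} now reads
\begin{equation}\label{Ffinal}
c\,\ell(T)^{-\theta}\leq F(T)\leq C\,\ell(T)^{-\theta}\,.
\end{equation}

Letting $T\to\infty$ gives \eqref{edge} for $\eta=0$. For $0<\eta\leq1$ and $x\geq1$, the spectral theorem implies
\[
F(x/\eta)-e^{1-x}F(1/\eta)\leq\nu_0([E,E+\eta])\leq e\,F(1/\eta)\,.
\]
By \eqref{Ffinal}, $F(x/\eta)\geq c\,x^{-\theta}F(1/\eta)$. For a suitable fixed $x$, the left side is thus at least $cF(1/\eta)$. Since $\ell(1/\eta)$ is comparable to $(\eta+1/m)^{-1}$, this completes the proof of Theorem~\ref{thm2}.\hfill\qed

\end{document}
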